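\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}

\newcommand\RR{\mathbb{R}}
\newcommand\Cx{\mathbb{C}}
\newcommand\CI{\mathcal{C}^\infty}
\newcommand\im{\operatorname{Im}}
\newcommand\re{\operatorname{Re}}
\newcommand\tr{\operatorname{tr}}
\newcommand\pa{\partial}
\newcommand\tho{\text{\textup{\th}}}
\newcommand\cQ{\mathcal{Q}}
\newcommand\cM{\mathcal{M}}
\newcommand\cR{\mathcal{R}}
\newcommand\cA{\mathcal{A}}
\newcommand\cJ{\mathcal{J}}
\newcommand\cE{\mathcal{E}}
\newcommand\sA{\mathsf{A}}
\newcommand\sB{\mathsf{B}}
\newcommand\sF{\mathsf{F}}
\newcommand\sG{\mathsf{G}}
\newcommand\sH{\mathsf{H}}
\newcommand\sJ{\mathsf{J}}
\newcommand\sK{\mathsf{K}}
\newcommand\sN{\mathsf{N}}
\newcommand\sV{\mathsf{V}}
\newcommand\sX{\mathsf{X}}
\newcommand\sZ{\mathsf{Z}}

\newtheorem{lemma}{Lemma}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}
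\theoremstyle{remark}
\newtheorem{rem}[lemma]{Remark}

\renewcommand{\theenumi}{\roman{enumi}}
\renewcommand{\labelenumi}{(\theenumi)}

\begin{document}

\title[Mode stability of Kerr--Newman--de Sitter]{On the mode stability of Kerr--Newman--de~Sitter black holes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove mode stability for the coupled gravitational and electromagnetic
perturbations of charged rotating black holes with a positive cosmological
constant, in the full subextremal range. The main tools are a boundary
pairing, a monotonicity
argument which survives superradiance, and an isomonodromic deformation of the
radial equation.
\end{abstract}

\maketitle

\section{Introduction and main results}

This paper concerns the linear perturbations of Kerr--Newman--de Sitter
spacetimes, which describe charged rotating black holes with cosmological
constant $\Lambda>0$. We show that the system governing their coupled
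gravitational and electromagnetic perturbations has no growing modes and no
modes of real frequency, {\em with no smallness assumption on the angular
momentum, the charge or $\Lambda$}. Such `mode stability' is a basic input of
the nonlinear theory. In the uncharged case, for instance, it is the hypothesis
under which Hintz, Petersen and Vasy \cite{HPV} extend the stability theorem of
\cite{HV} to large angular momenta.

For Kerr black holes, mode stability goes back to Whiting \cite{Whiting}. Real
frequencies were treated by Shlapentokh-Rothman \cite{SR} and by Andersson, Ma,
Paganini and Whiting \cite{AMPW}; see also the recent proof of Petersen and
Vasy \cite{PV}. For the Teukolsky equation on Kerr--de Sitter, Casals and
Teixeira da Costa \cite{CTdC} excluded part of the superradiant frequency range
by means of a hidden symmetry, which Hollands, Ishibashi and Zahn \cite{HIZ}
related to the sixth Painlev\'e equation. The Klein--Gordon equation on
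Kerr--de Sitter was treated in the full subextremal range by Hintz
\cite{HintzKG}.

When the black hole is charged, the Teukolsky equation is replaced by a coupled
system due to Chandrasekhar \cite[Chapter~11]{Chandra}. Only recently did Hintz
\cite{HintzKN} separate the Kerr--Newman perturbation equations and prove mode
stability for $\Lambda=0$. For $\Lambda>0$, the results known to us are those
of Kodama and Ishibashi \cite{KI} for non-rotating black holes, those of Hintz
\cite{HintzKNdS} for slowly rotating ones, and the numerical study of Sarkar et
al.\ \cite{Sarkar}.

One step of our proof is a one-dimensional analogue of the argument by which Vasy \cite{Vasy}, building on the
boundary pairing of Melrose \cite{Melrose}, proves the positivity of propagator
differences. For a formally self-adjoint operator, the commutator with a
regularizer produces one square for each radial set, whose sign depends on
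whether the set is a source or a sink. The signs agree for the Feynman and
anti-Feynman problems. For mixed problems they do not, and \cite{Vasy} points
out the simplest consequence: on the line, a plane wave is incoming at one end
and outgoing at the other, so the mixed problem has a kernel.

We convert the black hole problem into a formally self-adjoint problem on a
line. Outside a window of superradiant frequencies it is of Feynman or
anti-Feynman type, and the pairing excludes real modes at once. Inside the
window it is of mixed type. There we continue the boundary terms into the
interior as squares, and show that {\em a suitably convex potential barrier
restores positivity}.

To state the result, let $\ell=\Lambda/3$, $\alpha=\ell a^2$, $\Xi=1+\alpha$,
and
\begin{gather*}
g=\frac{\Delta}{\Xi^2\varrho^2}(dt-a\sin^2\theta\,d\phi)^2
-\frac{\varrho^2}{\Delta}dr^2-\frac{\varrho^2}{\Delta_\theta}d\theta^2
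-\frac{\Delta_\theta\sin^2\theta}{\Xi^2\varrho^2}(a\,dt-(r^2+a^2)\,d\phi)^2,\\
\Delta=(r^2+a^2)(1-\ell r^2)-2Mr+Q^2,\quad
\Delta_\theta=1+\alpha\cos^2\theta,\quad \varrho^2=r^2+a^2\cos^2\theta,
\end{gather*}
with $M>0$ and $Q\neq0$. The parameters are {\em subextremal} if $\Delta$ has
four distinct real roots. These then satisfy $r_3<0<r_0<r_1<r_2$, with the
event horizon at $r_1$ and the cosmological horizon at $r_2$.

Since $Q\neq 0$, in a perturbed solution of the Einstein--Maxwell equations one
can align the two real legs of a null tetrad with the principal null directions
of the Maxwell field. In the notation of \cite{GHP}, the quantities
$\Psi_0,\Psi_1,\kappa,\sigma$ vanish on the background. Their linearizations
are therefore gauge invariant, and they solve Chandrasekhar's system
\begin{equation}\label{eq:GHP}\begin{aligned}
(\tho-4\rho)\Psi_1-(\eth'-\tau')\Psi_0&=-(3\Psi_2-2\Phi_{11})\kappa,\\
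(\tho'-\rho')\Psi_0-(\eth-4\tau)\Psi_1&=(3\Psi_2+2\Phi_{11})\sigma,\\
(\tho-\rho-\bar\rho)\sigma-(\eth-\tau-\bar\tau')\kappa&=\Psi_0,\\
(\tho'+2\rho'-\bar\rho')\kappa-(\eth'+2\tau'-\bar\tau)\sigma&=-2\Psi_1.
\end{aligned}\end{equation}
These are two Bianchi identities, a Ricci identity, and an integrability
condition for Maxwell's equations; none contains $\Lambda$ explicitly. The
primed system governs $\Psi_4,\Psi_3,\kappa',\sigma'$. A {\em mode solution} is
a solution in $r_1<r<r_2$, with time dependence $e^{-i\omega t}$, which extends
smoothly to the axis and to the future event and cosmological horizons when
expressed in tetrads that are regular there.

\begin{thm}\label{thm:main}
Let $\Lambda>0$, and let $(M,a,Q)$ be subextremal with $a\neq0$, $Q\neq0$. Then
every mode solution of \eqref{eq:GHP}, or of the primed system, with
$\im\omega\geq0$ vanishes identically.
\end{thm}

\begin{rem}
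The frequency $\omega=0$ and the thresholds of superradiance are included. Like
Whiting's theorem, this is a statement about the master equations: it says that
the eight gauge invariants vanish for every non-decaying mode of the linearized
Einstein--Maxwell equations. We do not carry out the reconstruction of the
metric perturbation from them.
\end{rem}

\begin{rem}
We claim no priority for separability, for which see \cite{HintzKN,Sarkar}; we
derive it below in the form we need. The Euler transform in
Section~\ref{sec:reduction} is a relative of the transformations in
\cite{Whiting,Umetsu,CTdC}. Isomonodromic deformations were applied to black
hole scattering by Novaes and Carneiro da Cunha \cite{NC}, and monotonicity of
the modulus of outgoing solutions is a classical theme, see Hartman
\cite{Hartman}.
\end{rem}

We prove the positivity statement first, as the rest of the paper is arranged
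around it.

\begin{lemma}\label{lem:pairing}
Let $\cQ\in\CI(\RR_X)$ be real, and let $\psi''+\cQ\psi=0$. Suppose that
$\cQ(\pm\infty)=k_\pm^2$ with $k_\pm\in\RR$, and that near $\pm\infty$ both
$\cQ$ and $e^{-ik_\pm X}\psi$ are smooth functions of
$\rho_\pm=e^{\mp\kappa_\pm X}\geq0$, where $\kappa_\pm>0$. Then $\psi=0$ in
each of the following cases.
\begin{enumerate}
\item $k_+k_-\leq0$, and $k_\pm$ are not both zero.
\item $k_+k_->0$, the set $\{\cQ\leq0\}$ is a non-empty interval $[X_-,X_+]$,
outside it $(\cQ^{-1/2})''>0$, and $\pa_{\rho_\pm}\cQ\neq0$ at $\rho_\pm=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $a_\pm$ be the limits of $e^{-ik_\pm X}\psi$. Let
$\cJ_\epsilon=\chi(\epsilon X)$, where $\chi\in\CI_c$ is real and equals $1$
near $0$. By formal self-adjointness,
$$
0=\langle i[\pa_X^2+\cQ,\cJ_\epsilon]\psi,\psi\rangle
=-2\int\cJ_\epsilon'\im(\bar\psi\psi')\,dX\to2(k_+|a_+|^2-k_-|a_-|^2).
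$$
In case (i) one of $a_\pm$ vanishes, and hence so does $\psi$.

In case (ii) we may assume that $k_\pm>0$ and $\psi\neq0$. The flux
$J=\im(\bar\psi\psi')$ is then a positive constant. On $X<X_-$ put
$f=\cQ^{-1/2}$, so that $f'>0$, and let
$$
\cR=f\,|\psi'-i\psi/f|^2=f|\psi'|^2+f^{-1}|\psi|^2-2J.
$$
Then $\cR'=f'(|\psi'|^2-\cQ|\psi|^2)=\frac12f'\,(|\psi|^2)''$. As
$X\to-\infty$ we have $\cR=O(\rho_-^2)$, while $f'$ is comparable to $\rho_-$.
Integration by parts thus gives
$$
\tfrac12(|\psi|^2)'(X)=\frac{\cR(X)}{f'(X)}
+\int_{-\infty}^X\frac{f''}{(f')^2}\,\cR.
$$
Here $\cR\not\equiv0$, since otherwise both $|\psi|^2$ and $|\psi|^2/f=J$ would
be constant. So $(|\psi|^2)'(X_-)>0$, and in the same way
$(|\psi|^2)'(X_+)<0$. This is impossible, because $|\psi|^2$ is convex where
$\cQ\leq0$.
\end{proof}

We will apply this to Fuchsian equations. Given real numbers $e_1<e_2<e_3$ and
complex numbers $\nu_1,\nu_2$ and $\nu_3=\nu_1+\nu_2+2h$, write
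$e_{ij}=e_i-e_j$ and
$$
P(z)=\prod_{j=1}^3(z-e_j),\qquad V(z)=\sum_{j=1}^3\frac{\nu_j^2P'(e_j)}{4(z-e_j)}.
$$
By a {\em null solution} of an equation on $(e_1,e_2)$ we mean a nonzero
solution
$$
\psi\in(z-e_1)^{-i\nu_1/2}(e_2-z)^{i\nu_2/2}\,\CI([e_1,e_2]).
$$
When $\nu_1,\nu_2,h>0$, the strength of the barrier is measured by
$$
\cM=e_{31}\min(h\nu_1,\nu_1^2/2)+e_{32}\,h(\nu_2+h).
$$

\begin{cor}\label{cor:Heun}
Let $(e_1,e_2,e_3)=(0,k,1)$ and $\nu_1,\nu_2,h>0$. If $U_0>-\cM$ and
$U_1\geq0$, then $(P\psi')'+(V-U_0-U_1z)\psi=0$ has no null solution.
\end{cor}

\begin{proof}
We use Lemma~\ref{lem:pairing}(ii), with $dX=dz/P$ and the polynomial
$\cQ=P\cdot(V-U_0-U_1z)$. Primes now denote $z$-derivatives. With $k'=1-k$,
\begin{equation}\label{eq:Vnorm}
4V(z)=\frac{k\nu_1^2}{z}+\frac{kk'\nu_2^2}{k-z}-\frac{k'\nu_3^2}{1-z}.
\end{equation}
Since $\nu_3^2-\nu_1^2-\nu_2^2\geq4h(\nu_1+\nu_2+h)$, we have
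\begin{align*}
-\cQ'(0)/k&=U_0+\tfrac14\big((1+k)\nu_1^2+k'(\nu_3^2-\nu_2^2)\big)\geq U_0+\cM>0,\\
\cQ'(k)/(kk')&=U_0+U_1k+\tfrac14\big(\nu_3^2-\nu_1^2+(1-2k)\nu_2^2\big)\geq U_0+\cM>0.
\end{align*}
At $z_*=k\nu_1/(\nu_1+k'\nu_2)$,
$$
V(z_*)=-h(\nu_1+k'\nu_2)\frac{\nu_1+\nu_2+h}{\nu_1+\nu_2}\leq-\cM,
$$
so $\cQ(z_*)<0$. On the other hand $\cQ>0$ at $0$, $k$ and $1$, and $\cQ$ is
either a quartic with negative leading coefficient or has degree at most three.
Therefore {\em all roots $z_j$ of $\cQ$ are real}, and exactly two of them,
$z_1<z_2$, lie in $[0,k]$.

Let $L=\cQ'/\cQ$ and $N=-L'=\sum(z-z_j)^{-2}$. Since $L$ decreases between
roots, $L<0$ on $[0,z_1)$ and $L>0$ on $(z_2,k]$. Now
$\pa_X\cQ^{-1/2}=-\frac12PL\cQ^{-1/2}$, so $\pa_X^2\cQ^{-1/2}$ has the sign of
$$
N+\tfrac12L^2-LP'/P\geq|L|\sqrt{2N}-LP'/P.
$$
On $(0,z_1)$ this is positive because $\sqrt{2N}\geq2/(k-z)>-P'/P$. On
$(z_2,k)$ it is positive because $\sqrt{2N}\geq2/z>P'/P$.
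\end{proof}

The equation to which Section~\ref{sec:reduction} reduces \eqref{eq:GHP} has an
additional, apparent, singularity at a point $y>e_3$. It is
\begin{equation}\label{eq:model}\begin{gathered}
\Big(\frac{P}{y-z}\psi'\Big)'+\frac{V(z)-U(z)}{y-z}\,\psi=0,\\
U(z)=P(y)p^2+\frac{P(y)p}{y-z}-2(y-z)+V(y),
\end{gathered}\end{equation}
where $y=M^2/Q^2$ and $p$ is proportional to the separation constant. In
Section~\ref{sec:iso} we move $y$ to infinity without changing the monodromy,
and so reach Corollary~\ref{cor:Heun}. This requires a lower bound for $U(0)$,
which is proved in Section~\ref{sec:sphere}. Section~\ref{sec:proof} combines
these steps and passes to the upper half plane.

\section{Reduction to a formally self-adjoint equation}\label{sec:reduction}

We may assume that $a>0$ and $Q>0$, and that the mode is proportional to
$e^{im\phi}$ with $m\in\mathbb{Z}$. From now on
\begin{gather*}
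K(r)=\Xi\big(am-\omega(r^2+a^2)\big),\qquad\theta_j=-K(r_j)/\Delta'(r_j),\\
e_j=\ell(r_0+r_j)^2,\qquad\nu_j=2(\theta_0+\theta_j),\qquad h=2\theta_3,\\
\mu=M/Q,\qquad y=\mu^2,\qquad n=1-e_3/y.
\end{gather*}
As $\sum r_j=\sum\theta_j=0$, we have $0<e_1<e_2<e_3$ and
$\nu_3=\nu_1+\nu_2+2h$. Define $\beta_\pm>0$ and $D$ by
$$
\beta_+\beta_-=\alpha,\qquad\beta_+-\beta_-=y-1+\alpha,\qquad D=\beta_++\beta_-,
$$
and put $f_+(r)=\beta_++\ell r^2$, $f_-(r)=\beta_-/\ell-r^2$. Then
\begin{equation}\label{eq:factor}
\Delta=(\mu r-Q)^2+f_+f_-,\qquad y=(1+\beta_+)(1-\beta_-).
\end{equation}

\begin{lemma}\label{lem:par}
We have $e_1+e_2+e_3=2(1-\alpha)$, $0<n<1$, and
$$
\alpha\leq\min\big(\tfrac14e_1,\tfrac1{10}\big),\quad
\beta_-\leq\tfrac14e_1\leq\tfrac16,\quad \Xi/y\leq\tfrac65,\quad
1-\Xi/y\geq n-\tfrac53(1-n)e_1.
$$
Let $\omega$ be real. If $\nu_1=\nu_2=0$, then $h=\omega=0$. If
$\nu_1,\nu_2>0$, then
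\begin{equation}\label{eq:margin}
h>0,\qquad0<2a\omega<m,\qquad\cM\geq\frac{8\,\Xi^2a^2\omega^2}{ne_2(1+2e_1)}.
\end{equation}
\end{lemma}

\begin{proof}
Let $d_j=|r_0+r_j|$ and $r_{ij}=r_i-r_j$. Comparing coefficients in
$\Delta=-\ell\prod(r-r_j)$ gives the value of $\sum e_j$, the identity
$2M=\ell d_1d_2d_3$, and
$$
a^2+Q^2=\tfrac{\ell}{16}\big(4d_1^2d_2^2-(d_1^2+d_2^2-d_3^2)^2\big)\leq\tfrac14e_2d_1^2.
$$
Since $Q^2=M^2/y=\frac14(1-n)e_2d_1^2$, it follows that
\begin{equation}\label{eq:abound}
a^2\leq\tfrac14ne_2d_1^2.
\end{equation}
Thus $n>0$ and $\alpha\leq\frac14e_1e_2\leq\frac19(1-\alpha)^2$, which gives
the bounds for $\alpha$. By \eqref{eq:factor}, $f_-(r_0)\leq0$. Hence
$\beta_-\leq\ell r_0^2\leq e_1/4$ and $\Xi/y\leq(1-\beta_-)^{-1}\leq\frac65$.
Finally $e_3\geq\max(\frac35,1-\alpha-\frac12e_1)$, so
$\Xi/e_3-1\leq\frac53e_1$, while $1-\Xi/y=n-(1-n)(\Xi/e_3-1)$.

Expanding $-K/\Delta=\sum\theta_j/(r-r_j)$ at infinity gives
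$\sum\theta_jr_j=-\Xi\omega/\ell$ and $\sum\theta_jr_j^2=0$. With
$\Omega=\frac12\Xi\omega d_1$, these relations can be written as
\begin{gather*}
h=\frac{r_{20}}{2d_1}\nu_1+\frac{r_{10}}{2d_2}\nu_2,\\
4\Omega=\ell r_{20}r_{03}\nu_1+2\ell d_1r_{10}(\nu_2+h)
=2\ell d_1(d_2+d_3)h-\ell r_{20}r_{21}\nu_1.
\end{gather*}
This settles the case $\nu_1=\nu_2=0$. If $\nu_1,\nu_2>0$, then $h,\omega>0$.
Moreover $-2\theta_1=\nu_2+h>0$, so $am>\omega(r_1^2+a^2)\geq2a^2\omega$ by
\eqref{eq:abound}.

To estimate $\cM$, note that $\ell(d_2+d_3)^2\leq4$. The second formula for
$\Omega$ therefore gives $h\geq\Omega/\sqrt{e_1}\geq v$, where
$v=4\Omega/(1+4e_1)$. Consequently
$\min(h\nu_1,\nu_1^2/2)\geq v\nu_1-v^2/2$. Also
$\ell r_{20}r_{03}=\ell(d_3-d_1)(d_1+d_2)\leq\min(1,e_{31})$ and
$2\ell d_1r_{10}\leq e_{32}$. The first formula for $\Omega$ now yields
$$
\cM\geq4\Omega v-\tfrac12v^2=\frac{8(1+8e_1)}{(1+4e_1)^2}\Omega^2\geq\frac{8\Omega^2}{1+2e_1},
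$$
and \eqref{eq:abound} completes the proof.
\end{proof}

We next separate variables. Put
$$
x=\cos\theta,\quad w=-iax,\quad\zeta=r+w,\quad\eta=r-w,\quad
Y(w)=(w^2+a^2)(1-\ell w^2).
$$
We use the Kinnersley tetrad, in which
$\mathbf{l}=\pa_r+\Xi\Delta^{-1}((r^2+a^2)\pa_t+a\pa_\phi)$ and
$\sqrt{2\Delta_\theta}\,\eta\,\mathbf{m}=\Delta_\theta\pa_\theta+i\Xi(a\sin\theta\,\pa_t+\pa_\phi/\sin\theta)$.
The background quantities are
\begin{gather*}
\rho=-\frac1\zeta,\quad\rho'=\frac{\Delta}{2\zeta^2\eta},\quad
\tau=\frac{-i\sqrt Y}{\sqrt2\,\zeta\eta},\quad\tau'=\frac{-i\sqrt Y}{\sqrt2\,\zeta^2},\\
\Psi_2=\frac{Q^2-M\eta}{\zeta^3\eta},\quad\Phi_{11}=\frac{Q^2}{2\zeta^2\eta^2},
\end{gather*}
and the remaining spin coefficients are $\epsilon_{\rm NP}=0$,
$\gamma_{\rm NP}=\Delta'/(4\zeta\eta)-\rho'$,
$\beta_{\rm NP}=iY'/(4\sqrt{2Y}\eta)$ and
$\alpha_{\rm NP}=-\tau'-\bar\beta_{\rm NP}$. Write
\begin{gather*}
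(\Psi_0,\Psi_1,\kappa,\sigma)=E\cdot\Big(iYu_0,\ \frac{\sqrt Y}{\sqrt2\,\zeta}u_1,\
\sqrt{2Y}\zeta^2u_2,\ \frac{iY\zeta^2}{\eta}u_3\Big),\\
E=\exp\Big(-i\omega t+im\phi-i\int\frac{K(r)}{\Delta}dr-i\int\frac{K(w)}{Y}dw\Big).
\end{gather*}
Let $\cA_r=\Delta\pa_r+2\Delta'-2iK(r)$, $\cA_w=Y\pa_w+2Y'-2iK(w)$ and
$B_\pm=3M-3Q^2/\eta\pm Q^2\zeta/\eta^2$. Then \eqref{eq:GHP} becomes
\begin{equation}\label{eq:u}\begin{aligned}
(\cA_w-3Y/\zeta)u_0+(\pa_r+3/\zeta)u_1-2B_+u_2&=0,\\
(\cA_r-3\Delta/\zeta)u_0+(\pa_w+3/\zeta)u_1-2B_-u_3&=0,\\
(\pa_r+3/\zeta)u_3-(\pa_w+3/\zeta)u_2-\eta\zeta^{-2}u_0&=0,\\
(\cA_r-3\Delta/\zeta)u_2-(\cA_w-3Y/\zeta)u_3-2\eta\zeta^{-2}u_1&=0.
\end{aligned}\end{equation}

Let $\sigma_1,\sigma_3$ be the Pauli matrices, and set
\begin{gather*}
\sB(w)=\begin{pmatrix}\mu w&f_+(w)\\f_-(w)&-\mu w\end{pmatrix},\quad
\sJ(w)=\begin{pmatrix}0&f_+(w)\\-f_-(w)&0\end{pmatrix},\quad
\sN=\begin{pmatrix}0&\ell\\1&0\end{pmatrix},\\
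\sA(r)=\sB(r)-Q\sigma_3,\qquad \sK=\frac2D\big(K(w)\sN+\Xi\omega\sJ(w)\big).
\end{gather*}
The matrix $\sK$ is constant. Writing $\sA=\sA(r)$ and $\sB=\sB(w)$, we have
\begin{equation}\label{eq:Clifford}
\sA^2=\Delta,\quad\sB^2=Y,\quad\{\sA,\sK\}=2K(r),\quad\{\sB,\sK\}=2K(w).
\end{equation}

\begin{lemma}\label{lem:sep}
The equations
$$
\eta u_0=\tr\Phi,\quad\eta u_1=\tr(\sB\sA\Phi),\quad
2Q\zeta u_2=\tr(\sB\sigma_3\Phi),\quad2Q\zeta u_3=-\tr(\sigma_3\sA\Phi)
$$
determine a $2\times2$ matrix $\Phi$, and \eqref{eq:u} is equivalent to
$$
\cE:=(\sA\pa_r+2\sA'-i\sK)\Phi+(\pa_w\Phi)\sB+\Phi(2\sB'-i\sK)=0.
$$
\end{lemma}

\begin{proof}
Since $f_+(r)f_-(w)-f_-(r)f_+(w)=D\zeta\eta\neq0$, both
$\{1,\sB\sA,\sB\sigma_3,\sigma_3\sA\}$ and
$\{\sB,\sA,\sigma_3,\sB\sigma_3\sA\}$ are bases of the $2\times2$ matrices.
Substitute into \eqref{eq:u}, and multiply the four equations by $\eta$,
$\eta$, $-2Q\zeta$ and $2Q\zeta$. We have
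$$
\sA-\sB=\sigma_3(\mu\eta-Q+\zeta\eta\sN),\qquad
\sigma_3\sA+\sB\sigma_3=\mu\zeta-Q+\zeta\eta\sN.
$$
Hence the terms with a factor $1/\zeta$ or $1/\eta$ add up to $\tr(\sX\Phi)$,
where $\sX$ is respectively
$$
\sB(\sA'-2\sB'),\quad(\sB'-2\sA')\sA,\quad\sigma_3\sA'+\sB'\sigma_3,\quad
-2\sB(\sigma_3\sA'+\sB'\sigma_3)\sA.
$$
By \eqref{eq:Clifford} and $\{\sigma_3,\sK\}=0$, the four left hand sides are
then the traces of $\sB\cE$, $\sA\cE$, $\sigma_3\cE$ and $\sB\sigma_3\sA\cE$.
\end{proof}

For a mode solution, $\Phi$ is smooth at $r_2$. Since $\Psi_0,\kappa$ have
boost weight $2$ and $\Psi_1,\sigma$ have boost weight $1$, at $r_1$ we have
\begin{equation}\label{eq:bc}
\Phi\in(r-r_1)^{\varkappa}\CI,\qquad\sA\Phi\in(r-r_1)^{\varkappa+1}\CI,\qquad
\varkappa=-2-2i\theta_1,
\end{equation}
and $\re\varkappa\geq-2$ when $\im\omega\geq0$.

Identify a row $(\varphi_1,\varphi_2)$ of $\Phi$ with the column
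$S=e^{-i\int K/Y\,dw}(\varphi_2,-\varphi_1)^T$. Then $\cE=0$ reads
$(\sA\pa_r+2\sA'-i\sK)\Phi=T\Phi$, where the angular operator
$$
T=\sB\pa_w+2\sB'-i\sK^\perp,\qquad\sK^\perp=\sK-K\sB/Y,
$$
acts on each row. The matrix $\sigma_1\sB$ is Hermitian, and it is positive
definite for $|x|<1$. We use the norms
$$
|S|^2=Y\,S^*\sigma_1\sB S=\big(|YS_1|^2+|\sqrt Y(\sB S)_1|^2\big)/f_+,\qquad
\|S\|^2=\int_{-1}^1|S|^2dx.
$$
After multiplication by $e^{im\phi}$, the functions $YS_1$ and
$\sqrt Y(\sB S)_1$ have spin weights $2$ and $1$, and they are smooth on the
sphere when $S$ comes from a mode. In these components $T$ is an elliptic
operator on the sphere: its off-diagonal entries are multiples of $\eth$ and
$\eth'$, and the rest is a smooth bundle map. For real $\omega$ it is
self-adjoint, since $w$ is imaginary and each term of
$$
Y\sigma_1\sB T=\sigma_1Y\pa_wY+Y\sigma_1[\sB,\sB']-\tfrac i2Y\sigma_1[\sB,\sK]
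$$
is symmetric. Thus $T=T_0+\omega T_1$, where $T_0$ is self-adjoint with
resolvent in a Schatten class, and $T_1$ is a self-adjoint bundle map. From
$(\sK^\perp)^2=\sK^2-K^2/Y$ we get
\begin{equation}\label{eq:T1}
T_1^2+(\pa_\omega\sK)^2=\Xi^2a^2\frac{1-x^2}{1+\alpha x^2}\leq\Xi^2a^2.
\end{equation}

\begin{prop}\label{prop:reduction}
We have $P(y)=\mu^2D^2$ and $V(y)=\sK^2$. If \eqref{eq:GHP} or the primed
system has a nonzero mode solution with $\im\omega\geq0$, then $T$ has an
eigenvalue $\lambda$ for which \eqref{eq:model}, with $p=\lambda/(\mu D)$, has
a null solution.
\end{prop}

\begin{proof}
Keldysh's theorem \cite[Chapter~V]{GK} states that a bounded perturbation of a
self-adjoint operator with Schatten class resolvent has a complete system of
root vectors. Pair $\Phi$ with a root vector of $T^*$ of least height among
those for which the pairing is not identically zero. This gives an eigenvalue
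$\lambda$ of $T$ and a nonzero $\Cx^2$-valued solution of
\begin{equation}\label{eq:radial}
(\sA\pa_r+2\sA'-i\sK-\lambda)R=0
\end{equation}
which satisfies \eqref{eq:bc} and is smooth, hence analytic, at $r_2$.

We claim that \eqref{eq:radial} then has a nonzero {\em distributional}
solution which is supported in $r\geq r_1$, is smooth across $r_2$, and near
$r_1$ equals $\sum_{j\geq0}c_j\chi_+^{\varkappa+j}(r-r_1)$. Here
$\chi_+^s(\rho)=\rho_+^s/\Gamma(s+1)$. With $\sA=\sum\sA_j(r-r_1)^j$, the
conditions on the coefficients are $\sA_0c_0=0$ and
$$
\sA_0c_{j+1}+\big((\varkappa+j+2)\sA_1-i\sK-\lambda\big)c_j
+(\varkappa+j)(\varkappa+j+3)\sA_2c_{j-1}=0.
$$
The matrix $\sA_0$ is nilpotent and nonzero, and
$\sA_0((\varkappa+j+2)\sA_1-i\sK-\lambda)$ acts on its kernel as
$j\Delta'(r_1)$. So up to a factor there is exactly one such series $R^+$. It
converges by Frobenius' theorem, and we continue it as a solution to
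$r<r_2$.

If $\varkappa\neq-1,-2$, then $R$ is a multiple of $R^+|_{r>r_1}$, which proves
the claim. Otherwise $R$ and $R^+|_{r>r_1}$ are meromorphic at $r_1$. If one of
them has a pole, the difference of its boundary values at $r\pm i0$ is a
solution of the required form, supported at $r_1$. If neither does, then
$R^+|_{r>r_1}$ is a multiple of $R$, because a nonzero Wronskian has a pole at
$r_1$. This proves the claim, and we now write $R$ for the distributional
solution.

Next we send $r_0$ to infinity. The M\"obius map $z(r)$ with
$z_r=-\Delta'(r_0)/(r-r_0)^2$ and $z(r_1)=e_1$ satisfies $z(r_j)=e_j$ and
$\Delta z_r^2=P$. Replacing $R,\sA,K$ by $z_r^{-2}R,z_r\sA,z_rK$ preserves the
form of \eqref{eq:radial}, and $\sA$ becomes a quadratic polynomial in $z$ with
$\sA^2=P$. After conjugation by a constant matrix,
$$
\sA=\begin{pmatrix}A&z-\tilde y\\ \gamma(z)&-A\end{pmatrix},\qquad
\sK=\begin{pmatrix}K_{11}&K_{12}\\K_{21}&-K_{11}\end{pmatrix},
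$$
with $A$ constant and $\gamma$ a monic quadratic. The constants
$(\sA')^2-\{\sA,\sA''\}$ and $\frac12\tr([\sA,\sA']\sA'')$ are unchanged by
these operations. Before, they equal $3y-\sum e_j$ and $2\mu D$; after, they
equal $3\tilde y-\sum e_j$ and $2A$. So $\tilde y=y$, $A=\mu D$ and
$P(y)=\mu^2D^2$. The residue of $K\,dz/P$ at infinity gives $K_{12}=2\theta_0$.

With $\delta_\pm=A\pa_z-iK_{11}\pm\lambda$, the system is
$$
\delta_-R_1+\big((z-y)\pa_z+2-iK_{12}\big)R_2=0,\qquad
(\gamma\pa_z+2\gamma'-iK_{21})R_1=\delta_+R_2.
$$
Let $\pa^s$ be convolution with $\chi_+^{-s-1}$. It is invertible on
distributions supported in $z\geq e_1$, preserves smoothness near $e_2$, and
satisfies $[\pa^s,z]=s\pa^{s-1}$. Take $s=iK_{12}-2$ and $f=\pa^sR_1$. The
first equation gives $(z-y)\pa^{s+1}R_2=-\delta_-f$, so $f\neq0$. Applying
$\pa^{s+1}$ to the second gives
$$
(\gamma f')'+i(K_{12}\gamma'-K_{21})f'+(iK_{12}-K_{12}^2-2)f
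+\delta_+(z-y)^{-1}\delta_-f=0.
$$

To remove the imaginary first order term, put $\hat K=K-\theta_0P'$ and
$$
f=e^{i\int\hat K/P\,dz}\,\psi=\prod|z-e_j|^{-i\nu_j/2}\,\psi.
$$
The result is
$$
(z-y)\Big(\frac{P\psi'}{z-y}\Big)'
+\Big(\hat V-\lambda^2+\frac{A\lambda}{z-y}-2(z-y)\Big)\psi=0,
$$
where $\hat V=\hat K^2/P-K_{12}^2(z-y)-K_{11}^2$ has the same polar parts as
$V$. Since $\hat K=AK_{11}+\frac12(z-y)(K_{21}-K_{12}\gamma')$, we have
$\hat V(y)=0$ and $\hat V(\infty)=-\sK^2$. Thus $\hat V=V-V(y)$ and
$V(y)=\sK^2$, and we have obtained \eqref{eq:model}.

It remains to check the boundary conditions. We have
\begin{equation}\label{eq:signs}
\pa_\omega\nu_1>0>\pa_\omega\nu_2.
\end{equation}
Indeed, $\pa_\omega\nu_1$ is the divided difference at $r_0,r_1$ of the
increasing function $2\Xi(r^2+a^2)/(\ell(r_2-r)(r-r_3))$, while $\Delta'<0$ at
$r_0$ and $r_2$. So $\varkappa-s=-i\nu_1$ has non-negative real part. Hence $f$
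is a locally integrable function, which lies in $(z-e_1)_+^{-i\nu_1}\CI$ and is
smooth at $e_2$. This says that $\psi$ is a null solution.

Finally, the reflection $(t,\phi)\mapsto(-t,-\phi)$ turns the primed system
into \eqref{eq:GHP}, replaces $K$ by $-K$, and exchanges the boundary
conditions at $r_1$ and $r_2$. The spectrum of $T$ is unchanged, as one sees
from $S(w)\mapsto\sigma_3S(-w)$. The same argument, with distributions
supported in $z\leq e_2$, gives a null solution of the same equation.
\end{proof}

\section{Positivity along isomonodromic deformations}\label{sec:iso}

In this section $0<e_1<e_2<e_3<y$, $n=1-e_3/y$, and $p$ and the $\nu_j$ are
real. We begin with an elementary observation.

\begin{lemma}\label{lem:U}
If $V(y)\geq0$, then $U(z)\geq\min(U(0),2z)$ for $0\leq z\leq e_2$.
\end{lemma}

\begin{proof}
We have
\begin{equation}\label{eq:Udiff}
U(z)=U(0)+z\Big(2+\frac{P(y)p}{y(y-z)}\Big).
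\end{equation}
If the bracket is negative, then $p<0$ and $P(y)|p|/(y-z)>2y$. As
$P(y)\leq y(y-z)^2$, this forces $(y-z)|p|>2$. Hence
$$
U(z)\geq\frac{P(y)|p|}{y-z}\big((y-z)|p|-1\big)-2(y-z)>2z.\qedhere
$$
\end{proof}

\begin{prop}\label{prop:iso}
Suppose that $\nu_1,\nu_2,h>0$ and
\begin{equation}\label{eq:criterion}
U(0)+\cM>\max\big\{0,\ (\tfrac85-\tfrac35n)e_2-3e_1\big\}.
\end{equation}
Then \eqref{eq:model} has no null solution.
\end{prop}

\begin{proof}
As $\nu_3>\nu_2$, we have $V(y)\geq0$. So Lemma~\ref{lem:U} gives
\begin{equation}\label{eq:forward}
U(e_1)+\cM>0.
\end{equation}
Put $\xi=(y-e_3)p$. We say that we are in the {\em backward case} if
$\xi\geq0$, or if $-\frac12\leq\xi<0$ and $y-e_3\leq\frac18e_{31}$; the latter
implies $n\leq\frac19$. Otherwise we are in the {\em forward case}. By
\eqref{eq:Udiff}, $U(e_2)=U(0)+e_2(2+(1-e_1/y)\xi)$. In the backward case
\eqref{eq:criterion} therefore gives
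\begin{equation}\label{eq:backward}
U(e_2)-3e_{21}+\cM>0.
\end{equation}

An affine change of $z$ makes $(e_1,e_2,e_3)=(0,k,1)$. It preserves $\xi$ and
the form of \eqref{eq:model}, and it divides $U$, $V$ and $\cM$ by $e_{31}$. We
use this normalization for the rest of the proof, so that $V$ is given by
\eqref{eq:Vnorm}.

We now let $k$ vary. The theorem of R.~Fuchs, in Okamoto's Hamiltonian form
\cite{Okamoto}, \cite[Chapter~3]{IKSY}, states that the monodromy of
\eqref{eq:model} is constant up to conjugation when the $\nu_j$ are fixed and
$(y,p)$ follows the flow of the Hamiltonian $U(k)/(k(k-1))$, with time $k$.
More precisely, \eqref{eq:model} is then compatible, for all values of the
exponents, with
$$
k(k-1)\pa_k\psi=\frac{(y-k)z(z-1)\psi'-P(y)p\,\psi}{z-y}.
$$
(The references use the unknown $\prod(z-e_j)^{i\nu_j/2}\psi$ and the momentum
$p+\sum\frac{i\nu_j}{2(y-e_j)}$.) A null solution is a common eigenvector of
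the monodromies at $0$ and $k$, with eigenvalues $e^{\pi\nu_1}$ and
$e^{-\pi\nu_2}$. So {\em the existence of a null solution is preserved by the
flow}.

Introduce a time $s$ by $\dot k=kk'$, so that $k$ stays in a compact subset of
$(0,1)$ for bounded $s$. Hamilton's equations become
\begin{equation}\label{eq:flow}\begin{aligned}
\dot y&=-y\big(2(y-k)\xi+y-1\big),\\
\dot\xi&=(y-1)\big(\xi^2+\xi-2+V'(y)\big)-\frac{k'\xi^2}{y-1}.
\end{aligned}\end{equation}
For $y>1$, \eqref{eq:Vnorm} gives
$$
4V'(y)\leq-\frac{k'(\nu_3^2-\nu_2^2)}{(y-1)^2}<0,\qquad
4\pa_kV(y)\leq\frac{\nu_1^2+\nu_2^2-\nu_3^2}{y-1}<0.
$$
The total $k$-derivative of $U(k)$ equals its partial derivative, so
\begin{gather}
U(k)=\frac{y(y-k)}{y-1}\xi^2+y\xi-2(y-k)+V(y),\label{eq:Uk}\\
\frac{d}{dk}\big(U(k)-2k\big)=-\frac{y\xi^2}{y-1}+\pa_kV(y)<0.\label{eq:mono}
\end{gather}

Suppose for the moment that $y\to\infty$ at a finite value of $s$, with $\xi$
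bounded. Then $U(k)$ has a finite limit by \eqref{eq:mono}, so \eqref{eq:Uk}
forces $\xi\to1$ or $\xi\to-2$. Since $U(z)-U(0)=z(2+(y-k)\xi/(y-z))$, the
equation converges to that of Corollary~\ref{cor:Heun}, with $U_0=\lim U(0)$
and with $U_1=3$ or $U_1=0$ respectively. The normalized Frobenius solutions
converge as well, so a null solution persists in the limit. It thus suffices to
reach such a limit with $U_0+\cM>0$.

In the backward case we let $s$ decrease. As long as $-\frac12\leq\xi<0$,
\eqref{eq:flow} gives
$$
-\dot\xi\geq2(y-1)+\frac{c_0}{y-1},\qquad-\dot y/y\leq y-1,
$$
with $c_0>0$. So $y$ stays bounded, and so do $\dot y$ and
$\int|ds|/(y-1)$. Hence $y$ stays away from $1$, and $\xi$ reaches $0$ in
finite time. From then on $\xi\geq0$ and $-\dot y\geq y(y-1)$. Moreover
$d\xi/dy\leq C(1+\xi)$ for bounded $y$, and $\xi$ decreases when $\xi\geq2$ and
$y$ is large. Thus $y\to\infty$ in finite time with $\xi$ bounded, and
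$\xi\to1$. By \eqref{eq:mono}, $U(k)-3k+\cM$ increases as $k$ decreases. Its
limit is $U_0+\cM$, which is therefore positive by \eqref{eq:backward}.

In the forward case we let $s$ increase. For each $\xi_0\in[-2,0]$ the
condition $\xi\leq\xi_0$ is preserved. In particular $\xi\leq0$, so
\begin{equation}\label{eq:ydot}
\dot y\geq-y(y-1)(2\xi+1),
\end{equation}
and $y$ does not reach $1$ in finite time. By \eqref{eq:mono}, $U(k)$ is
bounded above. Since $U(k)\geq y(\xi^2+\xi-2)$, it follows that $\xi$ is
bounded.

If initially $\xi\geq-\frac12$, then initially $y>\frac98$. While
$\xi\geq-\frac12$, the quantity $y(2-\xi-\xi^2)$ is non-decreasing by
\eqref{eq:flow} and \eqref{eq:ydot}. So $y$ remains at least $\frac89$ times
its initial value, and $\dot\xi\leq-2(y-1)$ is bounded away from zero. In all
cases, then, either $y$ blows up or we arrive at $\xi\leq\xi_0<-\frac12$, after
which \eqref{eq:ydot} forces blow-up. Thus $y\to\infty$ in finite time, and
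$\xi\to-2$.

It remains to propagate \eqref{eq:forward}. From $U(0)=U(k)-2k-k\xi$ and
\eqref{eq:flow}--\eqref{eq:mono} one computes
$$
\Big(\frac{d}{ds}+k\frac{y-1}{y}\Big)U(0)
=\frac ky\Big(-(y-k)\xi+\frac{k'}4(\nu_3^2-\nu_2^2)
+\frac{\nu_1^2}{4y}\big(y-k+k(y-1)\big)\Big).
$$
The right hand side is at least $kk'h(\nu_2+h)/y$, while
$\dot\cM=-kk'h(\nu_2+h)$. Hence
$$
\Big(\frac{d}{ds}+k\frac{y-1}{y}\Big)\big(U(0)+\cM\big)\geq0,
$$
and $U_0+\cM>0$ in the limit.
\end{proof}

\section{Positivity on the sphere}\label{sec:sphere}

We return to the black hole, with $\omega$ real, and put $c=a\omega$. By
Proposition~\ref{prop:reduction}, if $\lambda$ is an eigenvalue of $T$, then
$U(0)$ is an eigenvalue of
$$
W=T^2+(D/\mu)T+\sK^2-2y.
$$
The point of this combination is that it obeys a Weitzenb\"ock formula which
remains regular both for small charge and near extremality. Let
\begin{gather*}
q=1-x^2,\quad\Theta=q(1+\alpha x^2),\quad b=1-\alpha+2\alpha x^2,\\
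\sH=\frac{\sJ}{ia\mu},\quad\sZ=3x+\sH,\quad\sG=\Xi(m-cq)+\tfrac12b\sZ.
\end{gather*}
The bundle map $\sH$ is self-adjoint, and $\sH^2=x^2+\Theta/y$. Thus
$|\sH|\leq1.1$ by Lemma~\ref{lem:par}.

\begin{lemma}\label{lem:Weitz}
There is a connection $\nabla$ along $(-1,1)_x$, compatible with $|\cdot|$,
such that $|\nabla\sH|\leq D/y$ and
$$
W=-\nabla\Theta\nabla+\sV,\qquad
\sV=b-\frac{\Xi^2}{2y}+\alpha\sZ^2+2\Xi c\sZ+\frac{\sG^2}{\Theta}.
$$
\end{lemma}

\begin{proof}
Conjugation by $e^{i\int K/Y\,dw}$ turns $T$ into $\sB\pa_w+2\sB'-i\sK$. By
\eqref{eq:Clifford} and $(\sB')^2=y-4\ell w^2$, it turns $W$ into
$$
Y\pa_w^2+(\tfrac52Y'-2iK+\sF)\pa_w+Y''-8\ell w^2-4iK'+2\sF'-i(D/\mu)\sK,
$$
where $\sF=\frac12[\sB,\sB']+(D/\mu)\sB=(2Y\sN-b\sJ)/\mu$. The terms of
positive order are those of $\nabla_wY\nabla_w$, where
$$
\nabla_w=\pa_w+\frac{\sN}{\mu}+\frac1Y\Big(\frac34Y'-iK-\frac{b\sJ}{2\mu}\Big)
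=\pa_w+\frac{\sN}{\mu}-\frac{ia\sG}{Y}.
$$
Put $\nabla=-ia\nabla_w$. It is compatible with the metric because $W$ is
symmetric. The remaining term is found from the definition of $\sK$ and the
identities
$$
Y'=2wb,\quad\sJ'=2w\sN,\quad\sN^2=\ell,\quad\{\sN,\sJ\}=y-b,\quad
b^2+4\alpha\Theta=\Xi^2.
$$
The multiples of $\sN$ cancel, and one is left with
$$
1-\alpha+12\alpha x^2-\frac{\Xi^2-2\alpha\Theta}{2y}+6\Xi cx
+(2\Xi c+6\alpha x)\sH+\frac{\sG^2}{\Theta}=\sV.
$$
Finally $[\sN,\sJ]=-D\sigma_3$, so $y\nabla\sH=D\sigma_3-2\mu w\sN$. This is
self-adjoint, and its square is $D^2-4y\alpha x^2$.
\end{proof}

\begin{prop}\label{prop:sphere}
Let $W_*=2-\frac{22}5\alpha-\frac65\beta_-$, so that
$W_*\geq\max(1.36,\,2-1.4e_1)$. For every eigenvalue of $T$,
\begin{enumerate}
\item $U(0)\geq W_*$, if $\omega=0$;
\item $U(0)\geq W_*-4.9\,\Xi c$, if $m=1$ and $c\geq0$;
\item $U(0)\geq1.97+0.8(1-\Xi/y)-6.8\,\Xi^2c$, if $m\geq2$ and $0\leq2c\leq m$.
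\end{enumerate}
\end{prop}

\begin{proof}
Let $S$ be an eigenfunction and $F$ a self-adjoint bundle map. Expanding
$\int\Theta|\nabla S+FS/\Theta|^2dx\geq0$ shows that $U(0)$ is at least any
pointwise lower bound of
$$
\sV_F=\sV+\nabla F-F^2/\Theta,
$$
provided that $\langle FS,S\rangle$ vanishes at $x=\pm1$. Note that $|S|$ is
bounded and that $\sG S$ vanishes at $x=\pm1$, since $S$ is smooth on the
sphere and the quadratic form of $W$ is finite. Below we write
$\alpha'=\alpha/\Xi\leq\frac1{11}$, so that $b/\Xi=1-2\alpha'q$ and
$(1+\alpha x^2)/\Xi=1-\alpha'q$.

For (i) and (ii) take $F=\sG+\frac32c\Theta$. Then
\begin{multline*}
\sV_F=\Big[\frac52b+\frac b2\nabla\sH-\frac{\Xi^2}{2y}+\alpha\sZ(\sZ+2x)\Big]\\
+\Xi c\Big(\frac{x+\sH}2+3\alpha'q(5x+\sH)-3m\Big)+c^2\Big(3\Xi q-\frac94\Theta\Big).
\end{multline*}
As $y-D=1-\alpha-2\beta_->0$, the square bracket is at least
$$
2b-\alpha x^2+\frac{b(1-\alpha-2\beta_-)-\Xi^2}{2y}
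\geq2-2\alpha-\frac{2\alpha+\beta_-}{y}\geq W_*.
$$
The last term of $\sV_F$ is non-negative. Since $q(5|x|+1.1)\leq3.1$, for $m=1$
the coefficient of $\Xi c$ is at least $-1.05-0.85-3$. This proves (i) and
(ii).

For (iii), first compare the potentials for $m\geq3$ and for $m=2$, at the same
$c$. As $2c\leq m$, their difference is
$$
\frac{\Xi(m-2)}{\Theta}\big(\Xi(m+2-2cq)+b\sZ\big)
\geq\frac{\Xi^2(m-2)}{\Theta}(3x^2-3|x|+0.9)\geq0.
$$
So we may use the potential for $m=2$. With $\tilde c=c-4\alpha'$ it equals
$$
b-\frac{\Xi^2}{2y}+\frac{\Xi^2}{\Theta}\Big((2+\tfrac12\sZ)^2+q(\tilde c\sZ-4c)+c^2q^2\Big).
$$
Let $n_x=1-(1+\alpha x^2)/y$, so that $n_x\geq n_1=1-\Xi/y\geq-\frac15$. Take
$$
F=\Xi\big(\tfrac32(1+x)+\gamma q\big),\qquad\gamma=\tfrac35\tilde c+\tfrac3{20}n_1.
$$
This is allowed: $F$ vanishes at $x=-1$, while $S$ vanishes at $x=1$ because
$\sG$ is invertible there. Using $2(1+\sH)=(1+\sH)^2+qn_x$, we get
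\begin{multline*}
\frac{1+\alpha x^2}{\Xi^2}\sV_F\geq
\Big(\frac{4+3x}{4q}+\frac{\tilde c}2\Big)(1+\sH)^2
+\Big(\frac{5+3x}4+\frac{\tilde cq}2\Big)n_x\\
+2+\tilde c(3x-1)-4c-\gamma(3+5x)
+q\Big(c^2-\gamma^2-\alpha'\big(\tfrac92-2\gamma x\big)\Big).
\end{multline*}
The coefficients of $(1+\sH)^2$ and $n_x$ are positive, as
$\tilde c\geq-\frac4{11}$. Drop the first term and replace $n_x$ by $n_1$. By
the choice of $\gamma$, what remains is
$$
2+\tfrac45n_1-\tfrac{34}5c+\tfrac{56}5\alpha'
+q\Big(c^2-\gamma^2+\tfrac12\tilde cn_1-\alpha'\big(\tfrac92-2\gamma x\big)\Big).
$$
Now $2\alpha'|\gamma|\leq\alpha'+\gamma^2/9$,
$\tilde c^2\leq c^2+\frac32\alpha'$ and $\tilde cn_1\geq cn_1-4\alpha'$. So the
coefficient of $q$ is at least
$$
\tfrac35c^2+\tfrac3{10}cn_1-\tfrac1{40}n_1^2-8\alpha'\geq-\tfrac1{40}-8\alpha'.
$$
Hence $\sV_F\geq\Xi^2(1+\alpha x^2)^{-1}(1.97+0.8n_1-6.8c)$, which implies
(iii).
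\end{proof}

\section{Real frequencies and the upper half plane}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix $m$. Call $(\omega,\lambda)$ a {\em resonant pair} if $\im\omega\geq0$,
$\lambda$ is an eigenvalue of $T$, and \eqref{eq:model} has a null solution. By
Proposition~\ref{prop:reduction} we must show that there are none. Note that by
Proposition~\ref{prop:sphere}(i) and Lemma~\ref{lem:U},
\begin{equation}\label{eq:static}
U\geq\min(1,2e_1)>0\ \text{on}\ [e_1,e_2],\quad
\text{if}\ \omega=0\ \text{and}\ \lambda\in\operatorname{spec}T_0.
\end{equation}
The lemma applies because $V(y)=4\ell\Xi^2a^2m^2/D^2\geq0$ when $\omega=0$.

{\em Real frequencies.} Let $\omega$, and hence $\lambda$, be real. In the
variable $X$ with $dX=(y-z)\,dz/P$, equation \eqref{eq:model} is of the form
considered in Lemma~\ref{lem:pairing}, and $k_-,k_+$ are negative multiples of
$\nu_1,\nu_2$. Part (i) of that lemma leaves only the cases $\nu_1=\nu_2=0$ and
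$\nu_1\nu_2>0$. In the first case $\omega=0$ and $V=0$ by Lemma~\ref{lem:par}.
Pairing the equation with $\psi$ then contradicts \eqref{eq:static}.

In the second case we may assume that $\nu_1,\nu_2>0$, replacing
$(\omega,m,\psi)$ by $(-\omega,-m,\bar\psi)$ if necessary. Then
\eqref{eq:margin} holds, so $m\geq1$, and for every $C>0$
$$
C\,\Xi^2c-\cM\leq\frac{C^2}{32}\,nI,\qquad I=\Xi^2e_2(1+2e_1).
$$
As $\Xi e_2\leq1-e_1/2$, Lemma~\ref{lem:par} gives
$I\leq\min(1.72,\,1+\frac74e_1)$. Proposition~\ref{prop:sphere} now yields
$$
U(0)+\cM\geq\begin{cases}
\max(1.36,\,2-1.4e_1)-0.76\,nI,&m=1,\\
1.97+0.8n-\frac43(1-n)e_1-1.445\,nI,&m\geq2.
\end{cases}
$$
We claim that both bounds exceed $\max\{0,\frac85-\frac35n-3e_1\}$. They are
affine in $n$, so it suffices to check $n=0$ and $n=1$. At $n=0$ the claim is
clear, as $e_1\leq\frac23$. At $n=1$ the bounds are at least
$\max(0.05,\,1.24-2.73e_1)$ and $\max(0.28,\,1.32-2.53e_1)$ respectively. Since
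$e_2\leq1$, we obtain \eqref{eq:criterion}. By Proposition~\ref{prop:iso},
there is no resonant pair with $\omega$ real.

{\em A bound for $\omega$.} Let $\im\omega>0$, and write
$V=\omega^2V_2+\omega mV_1+m^2V_0$. Let $S$ be a normalized eigenfunction, so
that $\lambda=\langle TS,S\rangle$ and $\lambda^2=\langle T^2S,S\rangle$.
Insert these in \eqref{eq:model}, multiply by $\bar\psi$ and integrate. There
are no boundary terms, by \eqref{eq:signs}. The result is
$C_2\omega^2+C_1\omega=C_0$ with real $C_j$, and so $C_2|\omega|^2+C_0=0$. By
\eqref{eq:T1}, \eqref{eq:static} and the spectral theorem for $T_0$,
$$
C_2\geq\int(V_2-\Xi^2a^2)\frac{|\psi|^2}{y-z}\,dz,\qquad
C_0>-m^2\int V_0\frac{|\psi|^2}{y-z}\,dz.
$$
The identity
$\frac{z-e_1}{e_{21}e_{31}}+\frac{e_2-z}{e_{21}e_{32}}=\frac{e_3-z}{e_{31}e_{32}}$
and the Cauchy--Schwarz inequality show that, for real $\omega$,
$$
4V\geq\frac{e_{31}e_{32}}{e_3-z}\big((\nu_1-\nu_2)^2-\nu_3^2\big)
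=-16\,\theta_1\theta_2\frac{e_{31}e_{32}}{e_3-z}\quad\text{on }(e_1,e_2).
$$
Taking $(\omega,m)=(1,0)$ and using $e_{31}<2$, we find
$$
V_2\geq\frac{4\Xi^2(r_1^2+a^2)(r_2^2+a^2)}{e_{31}(r_2-r_1)^2}>2\Xi^2a^2.
$$
Also $V_2$ has poles at $e_1$ and $e_2$, by \eqref{eq:signs}, while
$|V_0|\leq Ca^2/P$. We conclude that
\begin{equation}\label{eq:omega}
|\omega|\leq Ca|m|,
\end{equation}
with $C$ locally uniform in the parameters, including at $a=0$.

{\em A bound for $\lambda$.} We have $|\im\lambda|\leq|\omega|\,\|T_1\|$.
Suppose that $|\lambda|\to\infty$ along resonant pairs, with the parameters in
a compact set. Near $e_j$, $j=1,2$, write $\psi=|z-e_j|^{\gamma_j/2}\varphi$,
where $\gamma_1=-i\nu_1$ and $\gamma_2=i\nu_2$ are bounded and have
non-negative real part. In the variable $Z=|\lambda|^2|z-e_j|/|P'(e_j)|$, the
function $\varphi/\varphi(e_j)$ approaches ${}_0F_1(1+\gamma_j;Z)$ locally
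uniformly. The logarithmic derivative of this Bessel function is asymptotic to
$Z^{-1/2}$ for large $Z$.

So at the two points where $Z$ equals a large fixed constant, $|\psi|$
increases towards the interior of the interval. Between these points
$\re(U-V)>0$, so $|\psi|^2$ is a convex function of $X$. This is a
contradiction. Thus resonant pairs are locally uniformly bounded.

{\em Continuity.} The subextremal parameters with $a>0$, $Q>0$ can be described
by the roots $0<r_0<r_1<r_2$ together with $a$. Indeed
$\ell^{-1}=a^2+\frac12\sum r_j^2$ and $Q^2=\ell r_0r_1r_2|r_3|-a^2$, and $Q^2$
increases when $a$ decreases at fixed roots. So we can join the given
parameters, through subextremal ones with $a>0$ and $Q>0$, to an endpoint with
$a=0$, $Q>0$, distinct roots, and $M\neq Q$. Along this path $D$ is bounded
below and $T_1$ is uniformly bounded.

There are no resonant pairs near the endpoint. Otherwise we would have a
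sequence of them with $a\to0$, with $\omega\to0$ by \eqref{eq:omega}, and with
$\lambda$ bounded and within $O(|\omega|)$ of $\operatorname{spec}T_0$. A
subsequence would converge to a null solution of \eqref{eq:model} with all
$\nu_j=0$ and, by \eqref{eq:static}, with $U>0$. This is again excluded by
pairing with $\psi$.

Finally, resonant pairs are the common zeros of two functions of
$(\omega,\lambda)$. One is the Wronskian of the normalized Frobenius solutions
of \eqref{eq:model} at $e_1$ and $e_2$. The other is the Wronskian of the
solutions of $TS=\lambda S$ that are regular at $x=1$ and at $x=-1$. Both are
holomorphic near $\{\im\omega\geq0\}\times\Cx$ and continuous in the
parameters. Along the path their common zeros stay bounded and avoid
$\im\omega=0$. Hence the degree of this pair of functions, on the intersection
of a large ball with $\{\im\omega>0\}$, is constant, and so equals zero. The
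common zeros form a compact analytic set, hence a finite set, and each of them
contributes positively to the degree. There are therefore none.
\end{proof}

We close with two questions which the argument leaves open. The first is to
deduce from Theorem~\ref{thm:main} that non-decaying modes of the metric and
the Maxwell field are pure gauge, up to variations within the
Kerr--Newman--de Sitter family. This is the form of mode stability that an
extension of \cite{HintzKNdS} along the lines of \cite{HPV} would use. The
second concerns the extremal limits, where two of the $e_j$ collide. The
inequalities of Sections~\ref{sec:reduction} and~\ref{sec:sphere} are uniform
there, but the deformation of Section~\ref{sec:iso} would have to be replaced
by a confluent one.

\begin{thebibliography}{99}

\bibitem{AMPW} L.~Andersson, S.~Ma, C.~Paganini and B.~F. Whiting,
Mode stability on the real axis, {\em J. Math. Phys.} 58 (2017), 072501.

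\bibitem{CTdC} M.~Casals and R.~Teixeira da Costa,
Hidden spectral symmetries and mode stability of subextremal Kerr(-de Sitter)
black holes, {\em Comm. Math. Phys.} 394 (2022), 797--832.

\bibitem{Chandra} S.~Chandrasekhar,
{\em The mathematical theory of black holes}, Oxford University Press, 1983.

\bibitem{GHP} R.~Geroch, A.~Held and R.~Penrose,
A space-time calculus based on pairs of null directions,
{\em J. Math. Phys.} 14 (1973), 874--881.

\bibitem{GK} I.~C. Gohberg and M.~G. Krein,
{\em Introduction to the theory of linear nonselfadjoint operators},
American Mathematical Society, 1969.

\bibitem{Hartman} P.~Hartman,
On differential equations and the function $J_\mu^2+Y_\mu^2$,
{\em Amer. J. Math.} 83 (1961), 154--188.

\bibitem{HintzKNdS} P.~Hintz,
Non-linear stability of the Kerr--Newman--de Sitter family of charged black
holes, {\em Ann. PDE} 4 (2018), no.~11.

\bibitem{HintzKG} P.~Hintz,
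Mode stability for the Klein--Gordon equation on subextremal Kerr--de Sitter
spacetimes, arXiv:2608.25868.

\bibitem{HintzKN} P.~Hintz,
Perturbations of Kerr--Newman black holes: separation and mode stability,
arXiv:2609.33661.

\bibitem{HPV} P.~Hintz, O.~Petersen and A.~Vasy,
Conditional non-linear stability of Kerr--de Sitter spacetimes in the full
subextremal range, arXiv:2508.06620.

\bibitem{HV} P.~Hintz and A.~Vasy,
The global non-linear stability of the Kerr--de Sitter family of black holes,
{\em Acta Math.} 220 (2018), 1--206.

\bibitem{HIZ} S.~Hollands, A.~Ishibashi and J.~Zahn,
Hidden symmetry of Kerr--deSitter from manifest symmetry of Painlev\'e VI,
arXiv:2608.02259.

\bibitem{IKSY} K.~Iwasaki, H.~Kimura, S.~Shimomura and M.~Yoshida,
{\em From Gauss to Painlev\'e}, Vieweg, 1991.

\bibitem{KI} H.~Kodama and A.~Ishibashi,
Master equations for perturbations of generalised static black holes with
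charge in higher dimensions, {\em Prog. Theor. Phys.} 111 (2004), 29--73.

\bibitem{Melrose} R.~B. Melrose,
Spectral and scattering theory for the Laplacian on asymptotically Euclidian
spaces, in {\em Spectral and scattering theory}, Marcel Dekker, 1994, 85--130.

\bibitem{NC} F.~Novaes and B.~Carneiro da Cunha,
Isomonodromy, Painlev\'e transcendents and scattering off of black holes,
{\em J. High Energy Phys.} 07 (2014), 132.

\bibitem{Okamoto} K.~Okamoto,
Isomonodromic deformation and Painlev\'e equations, and the Garnier system,
{\em J. Fac. Sci. Univ. Tokyo Sect. IA Math.} 33 (1986), 575--618.

\bibitem{PV} O.~Petersen and A.~Vasy,
Dual modes in Kerr spacetimes and the Whiting transform: Mode stability
revisited, arXiv:2608.26034.

\bibitem{Sarkar} S.~Sarkar, S.~Gera, A.~Chowdhury, C.~Singha, S.~Mundakkal
Dasan and S.~Chakraborty,
Quasinormal modes of Kerr--Newman--de Sitter black holes: Linear stability and
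strong cosmic censorship conjecture, arXiv:2611.09606.

\bibitem{SR} Y.~Shlapentokh-Rothman,
Quantitative mode stability for the wave equation on the Kerr spacetime,
{\em Ann. Henri Poincar\'e} 16 (2015), 289--345.

\bibitem{Umetsu} H.~Umetsu,
A conserved energy integral for perturbation equations in the Kerr--de Sitter
geometry, {\em Prog. Theor. Phys.} 104 (2000), 743--755.

\bibitem{Vasy} A.~Vasy,
On the positivity of propagator differences,
{\em Ann. Henri Poincar\'e} 18 (2017), 983--1007; arXiv:1411.7242.

\bibitem{Whiting} B.~F. Whiting,
Mode stability of the Kerr black hole, {\em J. Math. Phys.} 30 (1989),
1301--1305.

\end{thebibliography}

\end{document}
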